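\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\Db}{\bar D}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{On critical collapse for equivariant wave maps: The supercritical side of the threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For co--rotational wave maps from $\mathbb R^{3+1}$ to $S^3$, Bizo\'n, Chmaj and Tabor conjectured that the stable manifold of the first excited self--similar solution $f_1$ separates dispersion from blow up via the ground state $f_0$. We prove the blow up half of this conjecture near every smooth solution with profile $f_1$. Through the data of such a solution passes a $C^1$ hypersurface of data with profile $f_1$, and all nearby data on one side of it blow up with profile $f_0$. The transition is universal and the blow up time obeys a power law. The main step is not perturbative: we show that a branch of the unstable manifold of $f_1$ is a connecting orbit from $f_1$ to $f_0$. The proof rests on two positivity properties of the equation along null rays. Dispersion on the other side of the hypersurface is not proved.
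\end{abstract}

\maketitle

\section{Introduction}

A wave map is a map $U$ from a spacetime to a Riemannian manifold which is stationary for the action $\int\langle\partial^\mu U,\partial_\mu U\rangle$. Maps from $\mathbb R^{3+1}$ to $S^3$ form the SU(2) sigma model. In cosmology they describe global textures, and in relativity they serve as a test case for questions about gravitational collapse. If $U(t,r\omega)=(\omega\sin\psi(t,r),\cos\psi(t,r))$ for $\omega\in S^2$, the map is called \emph{co--rotational} and the field equations become
\begin{equation}\label{eq:main}
\psi_{tt}-\psi_{rr}-\frac2r\psi_r+\frac{\sin2\psi}{r^2}=0,\qquad\psi(t,0)=0.
\end{equation}

Eq.~\eqref{eq:main} is energy supercritical. Small solutions are global \cite{Si}, but there are \emph{self--similar} solutions $f(\frac r{T-t})$ that become singular at time $T$. The \emph{ground state} $f_0(\rho)=2\arctan\rho$ is due to Shatah \cite{Sh} and Turok--Spergel \cite{TS}. Bizo\'n \cite[Theorem 1]{B} proved that for each $n\ge0$ there is a profile $f_n\in C^\infty[0,1]$ with $f_n(0)=0$ and $f_n(1)=\frac\pi2$ which takes the value $\frac\pi2$ exactly $n$ times in $[0,1)$. Throughout, $f_1$ is any such profile with $n=1$. Its uniqueness is not needed.

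From numerical experiments, Bizo\'n, Chmaj and Tabor \cite{BCT} drew two conjectures. The first says that $f_0$ is the profile of generic blow up. The second concerns the onset of blow up. It says that $f_1$ has a stable manifold of codimension one which is the threshold of singularity formation. Solutions starting close to it first approach $f_1$ and are then ejected, towards dispersion on one side and towards blow up via $f_0$ on the other. See also \cite{LHI} and, for higher dimensions, \cite{BBM}. This is the flat space counterpart of critical gravitational collapse.

The rigorous theory of self--similar blow up for Eq.~\eqref{eq:main} has centered on small perturbations of $f_0$. Donninger, Sch\"orkhuber and Aichelburg \cite{DSA} and Donninger \cite{D} reduced its stability to mode stability, which was established by Costin, Donninger and Xia \cite{CDX}. Stability is now known at critical regularity \cite{DW} and without symmetry \cite{DM}. For $f_1$, it is known that exactly one mode grows faster than the mode generated by time translation \cite{B}, \cite{DA}. Its role as a threshold has rested on numerics, cf.~\cite{BD}. The situation is similar for the supercritical cubic wave equation, where Glogi\'c and Sch\"orkhuber \cite{GS} proved codimension one stability of a self--similar solution, while the fate of the ejected solutions was explored numerically \cite{GMS}. Threshold theorems do exist in the energy critical case, e.g.~\cite{KNS}, but they depend on variational tools which are not available here.

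The difficulty is that an ejected solution is far from every known solution. For Eq.~\eqref{eq:main} one has to follow it from a profile that has no closed form to a second profile with a different blow up time. The energy gives no control at small scales, and no Lyapunov functional is known.

\subsection{Outline of the paper}
We prove two results.
\begin{itemize}
\item There is a smooth solution $\psi^+$ which is asymptotic to $f_1$ in the distant past and blows up with profile $f_0$ (Theorem \ref{thm:orbit}).
\item Near any smooth data that blow up with profile $f_1$ there is a $C^1$ function $\alpha$ with nonzero differential such that the profile is $f_1$ if $\alpha=0$ and $f_0$ if $\alpha>0$. In the latter case the transition takes place at the scale $\alpha^{1/\lambda_1}$, where $\lambda_1$ is the unstable eigenvalue of $f_1$, and at this scale the solution converges to $\psi^+$ (Theorem \ref{thm:main}).
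\end{itemize}
This settles the blow up half of the second conjecture near the critical solutions. For $\alpha<0$ we also obtain a universal limit $\psi^-$, but we do not show that it disperses.

In Sec.~\ref{sec:null} we write Eq.~\eqref{eq:main} as a transport equation on outgoing null cones and derive bounds on $f_1$. The formulation combines Christodoulou's variables for the scalar field \cite{Chr} with the reduction to the one--dimensional wave equation used in \cite{DSA}. Sec.~\ref{sec:mode} determines the unstable spectrum of $f_1$. Sec.~\ref{sec:unstable} is the core of the paper. There we show that $\psi^+$ is increasing in similarity time and that it never collapses faster than the ground state. Each of the two properties is used to propagate the other, and together they force convergence to $f_0$. Sec.~\ref{sec:nonlin} transfers this to the Cauchy problem.

The strategy has parabolic precedents. Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS} showed that a mean curvature flow leaving an unstable shrinker to one side is monotone under scaling and therefore has only stable singularities. Comparing the time derivative with a function of the solution goes back to Friedman and McLeod \cite{FM}. These arguments use the maximum principle, and our main task is to find a substitute for it.

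\subsection{Notations and conventions}
We set $X:=C[0,1]$ with the supremum norm $\|\cdot\|$. The symbol $\lesssim$ means $\le$ up to a constant factor. \emph{Outgoing rays} are the lines $u:=t-r=\mathrm{const}$ and \emph{incoming rays} are the lines $v:=t+r=\mathrm{const}$. For whichever solution $\psi$ is under discussion we abbreviate
\[
s:=\sin\psi,\quad c:=\cos\psi,\quad q:=1+c-s,\quad\eta:=\psi-\tfrac\pi2,\quad V:=2\cos2\psi,\quad N(\psi):=2\psi-\sin2\psi.
\]
Thus $N'=2-V=4s^2$, and $q>0$ for $0\le\psi<\frac\pi2$.

\section{Self--similar blow up in null coordinates}\label{sec:null}

\subsection{Transport equations}
Let $D:=r(\partial_r+\partial_t)$ and $\Db:=r(\partial_r-\partial_t)$. These operators act as $r\frac d{dr}$ along outgoing and incoming rays, respectively, and $\Db D=D\Db+D-\Db$. We put
\[
a:=D\psi,\qquad b:=\Db\psi,\qquad h:=\psi+a,\qquad y:=h-\tfrac\pi2,\qquad k:=Dh,\qquad P:=k+2h.
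\]
Each of the two equations
\begin{equation}\label{eq:h}
\Db h=\sin2\psi,\qquad D(\psi+b)=\sin2\psi
\end{equation}
is equivalent to Eq.~\eqref{eq:main}. Commuting the first one with $D$ gives
\begin{equation}\label{eq:P}
\Db k=k+Va-\sin2\psi,\qquad P-\Db P=\Sigma:=N'(\psi)(h-\psi)+N(\psi).
\end{equation}
Conversely, Eq.~\eqref{eq:P} says that $(D+1)(\Db h-\sin2\psi)=0$, so it implies Eq.~\eqref{eq:main} for functions that are regular at $r=0$.

Signs will be propagated by two elementary rules.
\begin{itemize}
\item[(in)] If $jw-\Db w\ge0$ on an incoming ray, then $w/r^j$ is nonincreasing in $r$ there.
\item[(out)] Suppose $w$ vanishes at $r=0$ and $Dw+\mu w>0$ on an initial segment $0<r<r_0$ of an outgoing ray, where $\mu\ge0$ is bounded. Then $w>0$ for $0<r\le r_0$.
\end{itemize}

\subsection{Similarity coordinates}
For a given \emph{tip} $T$ we use the coordinates
\[
\tau:=-\log(T-t+r),\qquad x:=\frac{2r}{T-t+r},\qquad\sigma:=1-x.
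\]
The backward lightcone of $(T,0)$ is $0\le x\le1$, and $\frac r{T-t}=\frac x{2-x}$. The level sets of $\tau$ are the outgoing rays, and
\[
D=x\partial_x,\qquad\Db=x(\sigma\partial_x-\partial_\tau),\qquad T-v=\sigma e^{-\tau}.
\]
Our evolution variable is $p:=P/x$. It determines
\begin{equation}\label{eq:recover}
h(x)=x\int_0^1\theta^2p(\theta x)\,d\theta,\qquad\psi(x)=x\int_0^1\theta(1-\theta)p(\theta x)\,d\theta,
\end{equation}
and Eq.~\eqref{eq:P} turns into
\begin{equation}\label{eq:p}
p_\tau=\sigma p_x-p+F(p),\qquad F(p):=\Sigma/x^2.
\end{equation}

The linear part generates the semigroup $S_0(\tau)p(x)=e^{-\tau}p(1-\sigma e^{-\tau})$, whose norm on each $C^j[0,1]$ is at most $e^{-\tau}$. The nonlinearity has the form $F(p)=(\psi/x)^2[hF_1(\psi)+\psi F_2(\psi)]$ with entire functions $F_1,F_2$. If $p\in C^j$, then $\psi/x$ and $x\partial_x(\psi/x)$ lie in $C^j$, while $h$ and $\psi$ lie in $C^{j+1}$ and vanish at $0$. Hence
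\begin{equation}\label{eq:gain}
F:C^j[0,1]\to C^{j+1}[0,1]\quad\mbox{is smooth for every }j\ge0,
\end{equation}
and $F$ and its derivatives are bounded on bounded sets. Consequently, Eq.~\eqref{eq:p} defines a smooth local semiflow on $X$. Solutions keep their initial regularity and exist as long as they are bounded. Since $F$ vanishes to third order at $0$, small solutions are global and bounded.

Let $\phi_n(x):=f_n(\frac x{2-x})$ and let $p_n$ be the corresponding stationary solution of Eq.~\eqref{eq:p}.

\begin{definition}
A solution $\psi$ \emph{blows up at time $T$ with profile $f_n$} if, in the coordinates with tip $T$, we have $\psi(\tau,\cdot)\to\phi_n$ in $C^1[0,1]$ as $\tau\to\infty$.
\end{definition}

In this case $(T-t)\psi_r(t,0)\to f_n'(0)\ne0$.

\begin{lemma}\label{lem:basic}
Let $p$ solve Eq.~\eqref{eq:p} with initial value in $C^1[0,1]$.
\begin{enumerate}
\item[(i)] If $p_*$ is stationary and $F(p(\tau))\to F(p_*)$ in $X$ as $\tau\to\infty$, then $p(\tau)\to p_*$ in $C^1[0,1]$. In particular, blow up with profile $f_n$ is equivalent to $p(\tau)\to p_n$ in $X$, and also in $C^1[0,1]$.
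\item[(ii)] If $p$ is defined for $\tau<\tau_1<\infty$ and stays bounded on some interval $0\le x\le\delta$, then it extends beyond $\tau_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), Duhamel's formula gives convergence in $X$ and then, by \eqref{eq:gain}, in $C^1$. The equivalence follows from \eqref{eq:recover} and the form of $F$. For (ii), note that $|F(p)(x)|\lesssim\|p\|/x$ and that the characteristics move towards $x=0$. Gronwall's inequality therefore bounds $p$ on $[\delta,1]$.
\end{proof}

\subsection{The first--order equations of the ground state}
Whatever its blow up time, the ground state satisfies $a=1-c+s$ and $b=s+c-1$. For a general solution we measure the defects by
\[
\Xi:=1-c+s-a,\qquad\Upsilon:=b+1-c-s,\qquad A:=\tfrac12(\Xi+\Upsilon)=1-\cos\psi-r\psi_t.
\]
Thus $A\ge0$ means that $\psi$ grows no faster than the ground state with the same value at the same point. All three functions are $O(x^2)$ at the axis. Since $\sin2\psi=q(1-c+s)=(1+c+s)(s+c-1)$, Eq.~\eqref{eq:h} gives
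\begin{equation}\label{eq:dirac}
D\Upsilon=q\,\Xi,\qquad\Db\,\Xi=(1+c+s)\Upsilon,\qquad DA=sa-\tfrac12(k-\sin2\psi).
\end{equation}

We also need a bound on $b$ for solutions that are nondecreasing in time.

\begin{lemma}\label{lem:b}
Let $\psi$ be a smooth solution with $\psi_x(\tau,0)>0$. Suppose $a>0$, $b\le a$ and $\psi\le\frac\pi2$ on $\{\tau\}\times(0,x_0]$. Then $b\le s(0.7+0.5c)<1$ on this segment.
\end{lemma}

\begin{proof}
The inequality is strict for small $x$, because $b/s\to1$. At a first point of equality we would have, using $Db=2sc-a$ and $a\ge b$,
\[
D\big[b-s(0.7+0.5c)\big]=2sc-(0.5+0.7c+c^2)a\le-s\,(0.35-1.26c+1.05c^2+0.5c^3).
\]
Since $c^3\ge\frac34c-\frac14$, the last bracket is at least $0.225-0.885c+1.05c^2$, which has negative discriminant. So the derivative is negative, a contradiction.
\end{proof}

\subsection{The first excited state}
Until the end of Sec.~\ref{sec:mode}, all quantities refer to $\psi=\phi:=\phi_1$ unless stated otherwise, and a prime denotes $\frac d{dx}$. Then $b=\sigma a$ and $\sigma k=\sin2\phi$. We set $g:=xa$ and $Q:=V/x^2$, so that
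\begin{equation}\label{eq:g}
\sigma g'=\sin2\phi,\qquad\mc Ag=0,\qquad\mbox{where }\mc A\zeta:=(\sigma\zeta')'-Q\zeta.
\end{equation}
Moreover,
\begin{equation}\label{eq:H}
D\big(\tfrac12\sigma a^2+\cos^2\phi\big)=-(\sigma+\tfrac x2)a^2.
\end{equation}
A smooth stationary solution is determined by $m:=\phi'(0)$, so $m\ne0$. By \eqref{eq:H}, $\cos^2\phi<1$ for $x>0$. Hence $0<\phi<\pi$ and $m>0$.

Let $x_e\in(0,1)$ be the point with $\phi(x_e)=\frac\pi2$. By \eqref{eq:g}, $g$ increases on $(0,x_e)$, we have $\phi>\frac\pi2$ on $(x_e,1)$, and $g$ decreases there. As $\phi(1)=\frac\pi2$, the function $g$ has exactly one zero $x_m\in(x_e,1)$, and $B:=-g(1)>0$. We will use the identity
\begin{equation}\label{eq:lagrange}
\big[\sigma(\zeta g'-\zeta'g)\big]'=-g\,\mc A\zeta.
\end{equation}

\begin{lemma}\label{lem:profile}
On $(0,x_e]$ we have $\Xi>0$, $\sigma\phi'>\cos\phi$ and $\inf DA/x^2>0$. On $[x_e,1]$ we have
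\[
\sin^2\eta<\tfrac15,\qquad y\ge-B>-\tfrac32,\qquad a\tan2\eta\ge-1.
\]
\end{lemma}

\begin{proof}
We have $A=1-c-\frac12g=\frac12(m^2-m)x^2+O(x^3)$. By \eqref{eq:dirac}, $\Xi$ and $\Upsilon$ have the same expansion, and on $(0,x_e]$ they solve a linear system with nonnegative coefficients. The value $m=1$ belongs to the ground state. If $m<1$, both functions stay negative, which contradicts $\Upsilon(x_e)=\sigma a>0$. Hence $m>1$ and $\Xi$, $\Upsilon$, $DA$ are positive on $(0,x_e]$. Since $DA=\frac{xs}\sigma(\sigma\phi'-c)$, the first assertion follows.

Next, $\zeta:=2x-1$ satisfies $\mc A\zeta\le-2+2(2x-1)/x^2\le0$ on $[\frac12,1]$. By \eqref{eq:lagrange}, $\zeta/|g|$ is nondecreasing for $x>\max\{x_m,\frac12\}$. Therefore $|g|\ge B(2x-1)$ there, which forces $x_m\le\frac12$. Writing $\eta_m:=\eta(x_m)=\max\eta$, we also get
\begin{equation}\label{eq:B}
\eta_m\ge\int_{1/2}^1\frac{|g|}{x^2}\,dx\ge(2\log2-1)B,\qquad\mbox{so}\qquad B\le2.6\,\eta_m.
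\end{equation}
On $[x_e,x_m)$ we regard $b>0$ as a function of $\eta$. Eq.~\eqref{eq:h} gives
\[
\frac d{d\eta}\frac{b^2}2=-\sigma\sin2\eta-b\le-\tfrac12\sin2\eta-b.
\]
In particular $b^2\ge\sin^2\eta_m-\sin^2\eta$. Lemma \ref{lem:b} gives $b(x_e)\le0.7$, and thus
\[
0.245\ge\tfrac12\sin^2\eta_m+\int_0^{\eta_m}\sqrt{\sin^2\eta_m-\sin^2\eta}\,\cos\eta\,d\eta=(\tfrac12+\tfrac\pi4)\sin^2\eta_m.
\]
So $\sin^2\eta_m<\frac15$, $\eta_m<\frac12$ and $B<\frac32$. By \eqref{eq:h}, $y$ decreases on $[x_e,1]$ to $y(1)=-B$.

The last inequality is only in question on $(x_m,1)$, where $a<0$. From $(x\eta)'=y\ge-B$ we get $x\eta\le B\sigma$, that is, $1/\sigma\le1+B/\eta$. From \eqref{eq:H} we get $\sigma a^2\le\cos2\eta-\cos2\eta_m$. Hence
\[
a^2\tan^22\eta\le\frac{\cos2\eta-\cos2\eta_m}{\cos^22\eta}\cdot\Big(1+\frac B\eta\Big)\sin^22\eta.
\]
The first factor is at most $(4\cos2\eta_m)^{-1}\le\frac5{12}$. The second is increasing for $\eta\le\frac12$, so by \eqref{eq:B} it is at most $3.6\sin^22\eta_m\le3.6\cdot\frac{16}{25}$. The product is at most $0.96$.
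\end{proof}

\section{Mode analysis}\label{sec:mode}

\subsection{The eigenvalue equation}
Let $L$ be the linearization of Eq.~\eqref{eq:p} at $p_1$ and $S(\tau)$ the semigroup it generates on $X$. By \eqref{eq:gain}, $F'(p_1)$ is compact. So the essential growth bound of $S$ is at most $-1$, and the spectrum of $L$ in $\Re\lambda\ge-\frac12$ consists of finitely many eigenvalues of finite multiplicity \cite[IV.2.12 and V.3.1]{EN}. The generalized eigenvectors are smooth, again by \eqref{eq:gain}.

A mode $e^{\lambda\tau}z(x)/x$ of the linearized Eq.~\eqref{eq:h} satisfies
\begin{equation}\label{eq:ev}
\sigma z''-\lambda z'=Qz.
\end{equation}
The eigenvalues with $\Re\lambda\ge0$ are thus the numbers for which Eq.~\eqref{eq:ev} has a nonzero solution $z\in C^\infty[0,1]$ with $z=O(x^2)$. Such a $z$ is unique up to a factor. The \emph{gauge mode} $z=g$, $\lambda=1$, comes from moving the tip. Its eigenvector is $\mb g:=(xp_1)'$.

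\subsection{Nonexistence of nonreal eigenvalues}
For an eigenfunction $z$ with $\nu:=\Re\lambda\ge0$ and $\lambda\ne0$ we define
\[
I:=\int_0^1\sigma^{\nu-1}(|z|^2)'\,dx.
\]
This converges for $\nu=0$ too, because Eq.~\eqref{eq:ev} gives $\lambda z'(1)=2z(1)$ and hence $(|z|^2)'(1)=0$.

\begin{lemma}\label{lem:I}
Every eigenvalue with $\Re\lambda\ge0$ is real. If $\lambda>0$, then $I>0$ and $\lambda$ is algebraically simple.
\end{lemma}

\begin{proof}
If $\nu>1$, then $I=(\nu-1)\int\sigma^{\nu-2}|z|^2>0$. For $0\le\nu\le1$ we use the Lipschitz weight
\[
w:=\frac{x^2}{2s(s+c)}\mbox{ on }[0,x_e],\qquad w:=-\frac1Q=\frac{x^2}{2\cos2\eta}\mbox{ on }[x_e,1].
\]
On $(x_e,1)$ we have $xw'/w=2+2a\tan2\eta\ge0$ by Lemma \ref{lem:profile}. On $(0,x_e)$,
\[
\frac{xw'}w=2-\frac as\cdot\frac{\cos2\phi+\sin2\phi}{s+c}>0.
\]
Indeed, $s+c>1$, and $0<a/s\le1+\tan\frac\phi2$ because $\Xi>0$. So $a/s$ and $\cos2\phi+\sin2\phi$ are both at most $\sqrt2$ if $\phi\le\frac\pi4$, and at most $2$ and $1$, respectively, if $\phi\ge\frac\pi4$.

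Eq.~\eqref{eq:ev} implies $\sigma(|z'|^2)'-2\nu|z'|^2=Q(|z|^2)'$. We multiply by $\sigma^{\nu-1}w$ and integrate by parts. Since $1+wQ$ equals $\cot\phi$ on $(0,x_e]$ and vanishes on $[x_e,1]$, this yields
\[
I+\big(\sigma^\nu w|z'|^2\big)\big|_{x=1}=-\int_0^{x_e}(\sigma^{\nu-1}\cot\phi)'|z|^2+\int_0^1\sigma^{\nu-1}(\sigma w'+\nu w)|z'|^2.
\]
The inequality $\sigma\phi'>c\ge(1-\nu)sc$ shows that $\sigma^{\nu-1}\cot\phi$ is decreasing. So the right--hand side is positive. Thus $I>0$ if $\nu>0$, and $I>-\frac12|z'(1)|^2$ if $\nu=0$.

On the other hand, Eq.~\eqref{eq:ev} gives
\[
\big(\sigma^\nu\,\Im(\bar zz')\big)'=\tfrac12\Im\lambda\;\sigma^{\nu-1}(|z|^2)'.
\]
For nonreal $\lambda$ it follows that $I=0$ if $\nu>0$, and $I=-|z'(1)|^2$ if $\nu=0$. Both are impossible.

Finally, let $\lambda>0$ and $z$ be real. A generalized eigenvector would give a smooth $\tilde z=O(x^2)$ with $\sigma\tilde z''-\lambda\tilde z'-Q\tilde z=z'$, and hence
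\begin{equation}\label{eq:dot}
\big[\sigma^\lambda(z\tilde z'-z'\tilde z)\big]'=\sigma^{\lambda-1}zz'.
\end{equation}
Integration would give $I=0$.
\end{proof}

\subsection{The real eigenvalues}

\begin{proposition}\label{prop:spec}
The only eigenvalues with $\Re\lambda\ge0$ are $1$ and one number $\lambda_1>1$. The eigenfunction for $\lambda_1$ can be chosen so that $z'/x>0$ on $[0,1]$.
\end{proposition}

\begin{proof}
In the variable $\xi=-\log\sigma$, the function $Y=\sigma^{(\lambda-1)/2}z$ satisfies
\[
-Y_{\xi\xi}+\sigma QY=-\tfrac14(\lambda-1)^2Y.
\]
The regular solution at energy zero comes from $g$ and has one zero. By Sturm's theory there is exactly one eigenvalue $\lambda_1>1$, and its eigenfunction is positive on $(0,1]$. This part is the argument of \cite{B} and \cite{DA}. For this eigenfunction, $(\sigma^{\lambda_1}z')'=\sigma^{\lambda_1-1}Qz$ is first positive and then negative, since $\phi<\frac{3\pi}4$. As $\sigma^{\lambda_1}z'$ vanishes at both ends, $z'>0$ on $(0,1)$. At the ends we have $z''(0)>0$ and $z'(1)=2z(1)/\lambda_1>0$.

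For the remaining cases we note a consequence of \eqref{eq:lagrange}:
\begin{equation}\label{eq:nosuper}
\mbox{no smooth }\zeta>0\mbox{ on }[x_m,1]\mbox{ satisfies }\mc A\zeta\le0\mbox{ there.}
\end{equation}
Otherwise $\sigma(\zeta g'-\zeta'g)$ would be nonincreasing, negative at $x_m$ and zero at $1$.

Let $0<\lambda\le1$. Denote by $z_\lambda$ the solution of Eq.~\eqref{eq:ev} which is regular at $1$ with $z_\lambda(1)=1$, and by $\hat z_\lambda$ the solution asymptotic to $x^2$ at $0$. The eigenvalues are the zeros of the Wronskian $W(\lambda):=\sigma^\lambda(z_\lambda\hat z_\lambda'-z_\lambda'\hat z_\lambda)$. By Sturm comparison with $g$, the function $\hat z_\lambda$ has at most one zero in $(0,1)$. The function $z_\lambda$ has at least one. Indeed, if $z_\lambda>0$ on $[x_m,1]$, then $(\sigma^\lambda z_\lambda')'<0$ there, so $z_\lambda'\ge0$ and $\mc Az_\lambda=(\lambda-1)z_\lambda'\le0$, contrary to \eqref{eq:nosuper}. At an eigenvalue we therefore have $z_\lambda=C\hat z_\lambda$ with $C<0$. Applying \eqref{eq:dot} to the $\lambda$--derivatives of $z_\lambda$ and $\hat z_\lambda$ gives $W'(\lambda)=I/(2C)<0$. Thus $W$ has at most one zero in $(0,1]$, and this is $\lambda=1$.

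Suppose finally that $z$ is an eigenfunction for $\lambda=0$. Then $z(1)=0$ and $z/\sigma$ is an eigenfunction for $\lambda=2$. So $\lambda_1=2$ and we may assume $z>0$ on $(0,1)$. On $[x_e,1]$ the function $Q=-1/w$ is negative and nondecreasing, and $\mc A(-z')=-Q'z\le0$. By \eqref{eq:nosuper}, $z'\ge0$ somewhere in $[x_m,1]$. Since $z''<0$ on $[x_e,1)$, we get $z'(x_e)>0$. But $(z'g-zg')'=-zg'/\sigma<0$ on $(0,x_e)$ and $g'(x_e)=0$, so $z'(x_e)<0$. This is a contradiction.
\end{proof}

Let $\mb e$ be an eigenvector for $\lambda_1$ with the sign chosen in Proposition \ref{prop:spec}. Let $\mb e\Lambda_1$ and $\mb g\Lambda_0$ be the spectral projections for $\lambda_1$ and $1$, where $\Lambda_0,\Lambda_1\in X^*$. Then there is an $\omega>0$ with
\begin{equation}\label{eq:semigroup}
\|S(\tau)-e^{\lambda_1\tau}\mb e\Lambda_1-e^\tau\mb g\Lambda_0\|\lesssim e^{-\omega\tau}.
\end{equation}
For the ground state we use \cite[Theorem 1.1]{CDX}: there is no mode which is smooth on the closed cone and has $\Re\lambda\ge0$, $\lambda\ne1$. The eigenvalue $1$ is simple by \eqref{eq:dot}, because $I=z(1)^2\ne0$. So \eqref{eq:semigroup} holds at $p_0$ as well, with $\mb g=(xp_0)'$ and without the term containing $\mb e$.

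\section{The unstable manifold}\label{sec:unstable}

\subsection{Construction of the two branches}
Let $\mc N(w):=F(p_1+w)-F(p_1)-F'(p_1)w$. Since $\|S(\tau)\|\lesssim e^{\lambda_1\tau}$, the equation
\[
w^\pm(\tau)=\pm e^{\lambda_1\tau}\mb e+\int_{-\infty}^\tau S(\tau-\tau')\mc N(w^\pm(\tau'))\,d\tau'
\]
can be solved for very negative $\tau$ by contraction in the norm $\sup e^{-\lambda_1\tau}\|w(\tau)\|$. This gives solutions $p^\pm=p_1+w^\pm$ of Eq.~\eqref{eq:p} on maximal intervals $(-\infty,\tau_\pm)$, with
\begin{equation}\label{eq:past}
p^\pm(\tau)=p_1\pm e^{\lambda_1\tau}\mb e+O(e^{2\lambda_1\tau})\qquad(\tau\to-\infty).
\end{equation}
Duhamel's formula for $S_0$ and \eqref{eq:gain} show inductively that \eqref{eq:past} holds in every $C^j[0,1]$. By Eq.~\eqref{eq:p} it may then be differentiated in $\tau$.

Let $\psi^\pm$ be the corresponding solutions of Eq.~\eqref{eq:main} for the tip $T=0$, and put $t_\pm:=-e^{-\tau_\pm}\le0$. They are smooth for $r\ge0$, $u<t_\pm$, $v\le0$. Eq.~\eqref{eq:main} forces their Taylor series at $r=0$ to be odd, so they define smooth wave maps.

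\subsection{Monotonicity}
In the rest of this section $\psi=\psi^+$.

\begin{proposition}\label{prop:mono}
In the region $v<t_+$ we have
\begin{equation}\label{eq:boot}
\frac{h_\tau}x>0,\qquad\eta<0.7,\qquad\frac{DA}{x^2}>0\ \mbox{ wherever }\psi\le\tfrac\pi2.
\end{equation}
Furthermore, the following statements hold there.
\begin{enumerate}
\item[(i)] $\psi>\phi_1$ for $x>0$, $\;0\le h\le\frac\pi2+2$, $\;b\le\sigma a$ and $b\le1$.
\item[(ii)] On each outgoing ray the set $\{\psi\le\frac\pi2\}$ is an initial segment, and $a,\Xi,\Upsilon\ge0$ on it.
\end{enumerate}
\end{proposition}

\begin{proof}
The quotients in \eqref{eq:boot} are continuous up to $x=0$. By \eqref{eq:past}, Proposition \ref{prop:spec} and Lemma \ref{lem:profile}, there is a $\tau_0$ such that \eqref{eq:boot} holds for $\tau\le\tau_0$. Here we use that $\psi>\phi_1$ for these $\tau$, so that $\psi\le\frac\pi2$ implies $x<x_e$. The sets $\{v\le v_0,\ \tau\ge\tau_0\}$ are compact, and empty for very negative $v_0$. So if \eqref{eq:boot} fails, it fails on a first incoming ray.

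It therefore suffices to assume \eqref{eq:boot} for $v<v_0$, where $v_0<t_+$, and to prove all assertions for $v\le v_0$. Note that along every incoming ray the functions $\psi,h,k,Dk,P_\tau,h_\tau$ converge, as $r\to\infty$, to their values for $\phi_1$ at $x=1$.

\smallskip
\emph{Step 1: The outgoing rays.}
If $(\tau,x)$ lies in $\{v\le v_0\}$, so does every $(\tau',x')$ with $\tau'\le\tau$ and $x'\le x$. From $(x\psi)_x=h$ we get $\psi_\tau>0$ for $x>0$. Hence $\psi>\phi_1$. Likewise $h$ is at least its value for $\phi_1$, which is nonnegative by Lemma \ref{lem:profile}. The formula for $\Db$ gives
\[
b=\sigma a-x\psi_\tau\le\sigma a,\qquad\sigma(xa)_x=\sigma k=\sin2\psi+xh_\tau\ge\sin2\psi.
\]
So $a>0$ on any initial segment $(0,x]$ on which $\psi\le\frac\pi2$.

Now let $\psi(\tau,x)\le\frac\pi2$ with $x>0$. Then $x<x_e$, so $\max_{[0,x]}\psi(\tau',\cdot)<\frac\pi2$ for very negative $\tau'$. Suppose this maximum first reaches $\frac\pi2$ at some $\tau'<\tau$. Then $\psi(\tau',\cdot)$ is increasing on $[0,x]$, and $\psi(\tau,x)>\psi(\tau',x)=\frac\pi2$, which is false. Thus $\{\psi\le\frac\pi2\}$ is an initial segment.

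On this segment $D\Xi+q\Xi=2DA$ and $D\Upsilon=q\Xi$. Rule (out), together with $b\le a$, gives for $x>0$
\begin{equation}\label{eq:cone}
\Xi>0,\qquad\Upsilon>0,\qquad\Xi+\Upsilon\le2(1-c),\qquad a\ge b\ge s+c-1.
\end{equation}
By Lemma \ref{lem:b}, $b<1$ on the segment, and $b\le0.7$ where $\psi=\frac\pi2$. Beyond that point $0<\eta\le0.7$, so $\psi+b$ decreases by \eqref{eq:h}. Hence
\begin{equation}\label{eq:bout}
b\le0.7-\eta\qquad\mbox{wherever }\eta\ge0.
\end{equation}

\emph{Step 2: The incoming rays.}
On an incoming ray, $\psi<\frac\pi2$ near the axis and $\psi>\frac\pi2$ for $x\ge x_e$. Wherever $\psi=\frac\pi2$ we have $\Db\psi=\Upsilon>0$. So $\psi$ crosses $\frac\pi2$ exactly once. We call the two pieces the \emph{inner} and the \emph{outer} part of the ray. On the outer part $\Db\eta\le0.7-\eta$ by \eqref{eq:bout}, which gives $\eta<0.7$.

By \eqref{eq:h}, $h$ increases with $r$ on the inner part and decreases to $\frac\pi2-B$ on the outer part. At the crossing $y=a=2-\Xi$. Therefore $h\le\frac\pi2+2$ everywhere, and
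\begin{equation}\label{eq:outer}
-\tfrac32<y\le2,\qquad a\le2\qquad\mbox{on the outer part.}
\end{equation}
This proves (i), (ii) and the second inequality in \eqref{eq:boot}.

\smallskip
\emph{Step 3: Positivity of $h_\tau$.}
Define the continuous weight
\[
E(\psi):=\begin{cases}0,&0\le\psi\le\frac\pi4,\\ N(\psi)-N(\frac\pi4),&\frac\pi4\le\psi\le\frac\pi2,\\ (1+\frac\pi2)\frac{0.7}{0.7-\eta},&0\le\eta<0.7,\end{cases}
\]
and let $\Omega:=P_\tau+Eh_\tau=Dh_\tau+(2+E)h_\tau$. Since $\partial_\tau$ commutes with $\Db$, Eqs.~\eqref{eq:h} and \eqref{eq:P} give
\[
\Omega-\Db\Omega=(N'+E-E'b)\,h_\tau+(4a\sin2\psi-EV)\,\psi_\tau.
\]
The first coefficient is nonnegative, by $b\le1$ on the inner part and by \eqref{eq:bout} on the outer part. The second is nonnegative on the inner part, where $a\ge0$ and $EV\le0$. On the outer part it equals $2\cos2\eta\,(E-2a\tan2\eta)$. This is positive, because
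\[
2a\tan2\eta\le4\cot(\tfrac\pi2-2\eta)\le\frac2{\frac\pi4-\eta}\le\frac8\pi\cdot\frac{0.7}{0.7-\eta}
\]
and $\frac8\pi<1+\frac\pi2$. Now $\Omega/r\to0$ as $r\to\infty$. By rule (in), $\Omega/r>0$ on each incoming ray, including its endpoint on the axis. Rule (out) gives $h_\tau>0$ for $x>0$, and at the axis $3h_\tau/x=\Omega/x>0$.

\smallskip
\emph{Step 4: Positivity of $DA$, the outer part.}
We will show that
\[
Z:=D^2A+(3-2c)DA
\]
is positive on the inner part. Its sign at the crossing is determined by the outer part. There we consider $\kappa_1:=2y-k$ and $\kappa_2:=\kappa_1-Dk$. Commuting \eqref{eq:P} with $D$ gives
\[
\Db Dk=2Dk+(V-1)k-3Va+(1-4a^2)\sin2\psi.
\]
With $a=y-\eta$, $\sin2\psi=-\sin2\eta$ and $V=-2\cos2\eta$ we obtain
\begin{align*}
\kappa_1-\Db\kappa_1&=4y\sin^2\eta+3\sin2\eta+2\eta\cos2\eta,\\
2\kappa_2-\Db\kappa_2&=4\kappa_1\cos^2\eta+2(\sin2\eta-2\eta\cos2\eta)+4a^2\sin2\eta.
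\end{align*}
By \eqref{eq:outer}, the first right--hand side is at least $6\sin\eta\,(\cos\eta-\sin\eta)\ge0$. Since $\kappa_1$ is bounded along the ray, rule (in) gives $\kappa_1\ge0$. The second right--hand side is then positive for $0<\eta<0.7$, and so $\kappa_2>0$ at the crossing. At that point $s=1$ and $c=0$, and \eqref{eq:dirac} yields $DA=\frac12\kappa_1$ and $D^2A=-\kappa_1-\frac12Dk$. Hence $Z=\frac12\kappa_2>0$ at the crossing.

\smallskip
\emph{Step 5: Positivity of $DA$, the inner part.}
From \eqref{eq:h}, \eqref{eq:P} and \eqref{eq:dirac} we compute
\begin{align*}
G:=DA-\Db DA&=s(a+b)-cab-s\sin2\psi+\tfrac12V(a-b)\\
&=-2(1-s)(s+c)A+2s(1-c)\Upsilon+c\,\Xi\Upsilon.
\end{align*}
The commutation rule then gives
\[
2Z-\Db Z=DG+2(1-c)G+(4-2c-2sb)DA.
\]
We insert $D\Upsilon=q\Xi$, $D\Xi=2DA-q\Xi$ and $b=s+c-1+\Upsilon$. With $J:=2sq+2c(s+c-1)\ge0$, the result is
\begin{align*}
2Z-\Db Z={}&\big[4(1-c)+2(c-s)\Upsilon\big]DA\\
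&+a\Upsilon\big[2(1-c)(1+2c)-s\Xi\big]+2(1-c)\Upsilon\big[2s(1-c)+c\,\Xi\big]\\
&+\big[aJ-4(1-c)(1-s)(s+c)\big]A+q\,\Xi\big[2s(1-c)+c(\Xi-\Upsilon)\big].
\end{align*}
We have $DA\ge0$ by continuity, and $0\le\Xi,\Upsilon\le2(1-c)$ by \eqref{eq:cone}. So the first two lines are nonnegative. For the third line we use $a\ge s+c-1$ and the identity
\[
(s+c-1)J=4(1-s)(1-c)(1+2c).
\]
They show that the coefficient of $A$ is at least $4(1-s)(1-c)q$. Since $A\ge\frac12\Xi$, the third line is at least
\[
q\,\Xi\big[2(1-c)+c(\Xi-\Upsilon)\big]\ge0.
\]
By Step 4 and rule (in), $Z/r^2>0$ on the inner part of each incoming ray, including the axis. Rule (out) gives $DA>0$ for $x>0$, and at the axis $3DA/x^2=Z/x^2>0$. This proves \eqref{eq:boot} for $v\le v_0$.
\end{proof}

\begin{lemma}\label{lem:finite}
We have $\tau_+<\infty$.
\end{lemma}

\begin{proof}
Otherwise Proposition \ref{prop:mono} holds for all $x<1$. By continuity and \eqref{eq:past}, $\eta(\tau,1)$ is then positive, nondecreasing and at most $0.7$, while $h(\tau,1)$ is bounded. But at $x=1$ Eq.~\eqref{eq:h} reads $h_\tau=\sin2\eta$, a contradiction.
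\end{proof}

Multiplying $\mb e$ by a positive number shifts $\tau$. From now on $\mb e$ is normalized so that $\tau_+=0$, that is, $t_+=-1$.

\subsection{Convergence to the ground state}

\begin{theorem}[The connecting orbit]\label{thm:orbit}
The solution $\psi^+$ is smooth for $t-r<-1$, $t+r\le0$. It satisfies
\[
\lim_{\mu\to\infty}\psi^+(\mu t,\mu r)=f_1\big(\tfrac r{|t|}\big)\qquad(t<0,\ r\le|t|),
\]
and it blows up at time $-1$ with profile $f_0$.
\end{theorem}

\begin{proof}
Only the last assertion remains to be proved. In this proof $(\tau,x)$ and $p$ refer to the new tip $-1$. The functions $\psi,a,b,h,P,\Xi,\Upsilon$ do not depend on the choice of tip.

By continuity, Proposition \ref{prop:mono} gives the following on $\mathbb R\times[0,1]$. The functions $\psi$ and $h$ are nonnegative and bounded, $\eta\le0.7$, $b\le1$, and $a\le0$ implies $b\le0$. Statement (ii) holds for the set $\{\psi<\frac\pi2\}$. In particular, $h\le3\psi$ on that set. Along incoming rays $P=r\int_r^\infty\Sigma\,r'^{-2}dr'$, so $P$ and $k$ are bounded. We write $\gamma(\tau):=\psi(\tau,1)$ and $H(\tau):=h(\tau,1)$. Then
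\[
\gamma'=-b(\tau,1),\qquad H'=-\sin2\gamma.
\]

\emph{Step 1: No concentration at the axis.}
Suppose that $(\psi,h)$ converges locally uniformly on $(0,1]$ to the pair associated with $p_*$, where $p_*=0$ or $p_*=p_0$. We claim that $p\to p_*$ in $X$.

There is an $x_0>0$ such that $\psi\le\frac12$ on $[0,x_0]$ for large $\tau$, by (ii). In this region $\Db\psi\ge s+c-1\ge\psi(1-\psi)$. So $\frac\psi{(1-\psi)r}$ is nondecreasing in $r$ along incoming rays. On such a ray $r$ is proportional to $x/\sigma$. Hence $\psi\lesssim x$ and $|F(p)|\lesssim x$, uniformly for large $\tau$. It follows that $F(p)\to F(p_*)$ in $X$, and Lemma \ref{lem:basic} proves the claim.

\smallskip
\emph{Step 2: $\gamma\ge\frac\pi2$.}
Suppose $\gamma<\frac\pi2$ at some time. Then $\gamma'\le1-\sin\gamma-\cos\gamma$ from that time on, and $\gamma\to0$. By (ii), $\psi$ and $h$ tend to zero uniformly, so $p\to0$ by Step 1. The data on a late outgoing ray are then small, and they remain small if the tip is moved slightly to the future. So $P/r$ stays bounded in a neighborhood of $(t,r)=(-1,0)$. By Lemma \ref{lem:basic}(ii), $p^+$ extends beyond $\tau_+$, a contradiction.

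\smallskip
\emph{Step 3: Convergence on the lightcone.}
By Step 2, $H$ is nondecreasing. It has a finite limit $H_\infty$, and thus $\gamma-\frac\pi2$ is integrable at $+\infty$. Since $\gamma'\ge-1$, we conclude that $\gamma\to\frac\pi2$.

Moreover, $H_\infty>\frac\pi2$. Otherwise $a=H-\gamma\le0$ on the entire ray $x=1$, so $b\le0$ and $\gamma$ is nondecreasing. This is impossible, since $\gamma>\frac\pi2$ for very negative $\tau$ by Proposition \ref{prop:mono}(i).

\smallskip
\emph{Step 4: Convergence inside the cone.}
Let $(\psi_\infty,h_\infty)$ be the solution on $(0,1]$ of
\[
x\psi_\infty(x)=\frac\pi2-\int_x^1h_\infty,\qquad h_\infty(x)=H_\infty-\int_x^1\frac{\sin2\psi_\infty(\xi)}{\xi(1-\xi)}\,d\xi.
\]
The first equation compensates for the factor $(1-\xi)^{-1}$. So this is a Volterra system with a Lipschitz nonlinearity, and it has a unique solution, which is a stationary solution of Eq.~\eqref{eq:h}.

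Put $M(x):=\limsup_{\tau\to\infty}|h(\tau,x)-h_\infty(x)|$. Since $k$ is bounded, $M(x)\to0$ as $x\to1$. From $x\psi=\gamma-\int_x^1h$ we get $\limsup_{\tau\to\infty}|\psi-\psi_\infty|\le\frac1x\int_x^1M$. We integrate $\Db h=\sin2\psi$ along incoming rays from $x$ to $x'<1$, let $\tau\to\infty$ using Fatou's lemma, and then let $x'\to1$. This gives
\[
M(x)\le\int_x^1\frac2{\xi^2(1-\xi)}\int_\xi^1M\;d\xi\le\int_x^1\frac2{\xi^2}\sup_{[\xi,1]}M\;d\xi.
\]
By Gronwall's inequality, $M=0$. As $a$ and $k$ are bounded, $(\psi,h)\to(\psi_\infty,h_\infty)$ locally uniformly on $(0,1]$.

\smallskip
\emph{Step 5: Identification of the limit.}
Since $\psi_\infty'(1)=H_\infty-\frac\pi2>0$, we have $0<\psi_\infty<\frac\pi2$ on some interval $(1-\delta,1)$. For $x$ in this interval and large $\tau$, both $\Xi$ and $\Upsilon=\sigma a-x\psi_\tau+1-c-s$ are nonnegative. Averaging over $[\tau,\tau+1]$ and passing to the limit gives $\Xi_\infty,\Upsilon_\infty\ge0$. But $D\Upsilon_\infty=q\,\Xi_\infty\ge0$ and $\Upsilon_\infty(1)=0$. So $\Upsilon_\infty=\Xi_\infty=0$ on $(1-\delta,1)$. At $x=1$ this says $H_\infty=\frac\pi2+2$, and hence $\psi_\infty=\phi_0$ by uniqueness. Step 1 finishes the proof.
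\end{proof}

\section{The nonlinear perturbation theory}\label{sec:nonlin}

\subsection{The Cauchy problem}
The function $\psi/r$ solves a radial wave equation on $\mathbb R^{5+1}$ with a smooth nonlinearity. Fix $R>0$ and let $\mc D$ be the space of radial data $\mb d=(\psi/r,\psi_t/r)|_{t=0}$ in $H^6\times H^5$ on the ball of radius $R$ in $\mathbb R^5$. Standard local theory gives a maximal solution for $0\le t<T(\mb d)$, $v<R$. It depends smoothly on $\mb d$, it is smooth if $\mb d$ is, and $T(\mb d)<R$ only if $\psi/r$ becomes unbounded. By Sobolev embedding, $\psi/r$ is of class $C^3$.

Away from the axis $r\psi$ solves a one--dimensional wave equation with bounded source. So $\psi/r$ can become unbounded only at $r=0$. It follows that $\psi$ persists as long as the associated solution of Eq.~\eqref{eq:p} does. In particular, if the latter converges to $p_n$ for a tip $T<R$, then $T(\mb d)=T$.

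For an outgoing ray $u=u_0$ and a tip $T>u_0$, the initial value for Eq.~\eqref{eq:p} is
\begin{equation}\label{eq:pT}
p^T(x)=\frac{T-u_0}2\,\frac Pr\Big|_{u=u_0,\ r=\frac12(T-u_0)x},\qquad\mbox{and}\qquad(T-u_0)\partial_Tp^T=(xp^T)_x.
\end{equation}
The map $(\mb d,T)\mapsto p^T\in X$ is $C^1$ as long as this segment lies in the domain of the solution.

\subsection{Stable manifolds}
Because of \eqref{eq:semigroup}, the Lyapunov--Perron construction (see e.g.~\cite{CL}) applies at $p_1$. It yields $C^1$ functions $\Gamma_0,\Gamma_1$ near $0$ in $\ker\Lambda_0\cap\ker\Lambda_1$, vanishing at $0$ together with their derivatives, with the following properties. Write $w=p-p_1$ and
\[
G_j(p):=\Lambda_jw-\Gamma_j(w-\mb g\Lambda_0w-\mb e\Lambda_1w),\qquad j=0,1.
\]
Solutions that stay close to $p_1$ for all later times satisfy $G_0=G_1=0$. Solutions that start close to $p_1$ with $G_0=G_1=0$ satisfy $\|w(\tau)\|\lesssim e^{-\omega\tau}\|w(0)\|$, after decreasing $\omega$. At $p_0$ the same holds with a single function $\tilde G_0$.

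\begin{lemma}\label{lem:open}
Let $\psi$ be $\psi^+$ or a solution with data in $\mc D$, and suppose it blows up with profile $f_0$ at time $T$ (with $T<R$ in the second case). If $u_0<T$ is close to $T$ and $\delta>0$ is small, then every solution for which $P/r$ is uniformly close enough to that of $\psi$ on $\{u=u_0,\ v\le T+\delta\}$ blows up with profile $f_0$ at a time in $(T-\delta,T+\delta)$.
\end{lemma}

\begin{proof}
For $u_0$ close to $T$ we have $\tilde G_0(p^T)=0$. By \eqref{eq:pT} and Lemma \ref{lem:basic}, $(T-u_0)\partial_Tp^T$ tends to the gauge eigenvector as $u_0\to T$. So $T'\mapsto\tilde G_0(p^{T'})$ has positive derivative at $T$ and takes opposite signs at $T\pm\delta$. These signs persist for nearby solutions. The intermediate value theorem provides a tip for which the perturbed solution lies on the stable manifold of $p_0$.
\end{proof}

In particular, the set $\mc B_0\subset\mc D$ of data that blow up before time $R$ with profile $f_0$ is open.

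\subsection{The evolution of near--critical data}

\begin{theorem}[Collapse beyond the threshold]\label{thm:main}
Let $\mb d_0\in\mc D$ be smooth data that blow up at time $T_0<R$ with profile $f_1$. There are a neighborhood $\mc U$ of $\mb d_0$ and $C^1$ functions $\alpha,T_*:\mc U\to\mathbb R$ with $\alpha(\mb d_0)=0$, $d\alpha\ne0$ and $T_*(\mb d_0)=T_0$ such that the following holds for $\mb d\in\mc U$.
\begin{enumerate}
\item[(i)] If $\alpha(\mb d)=0$, the solution blows up at time $T_*(\mb d)$ with profile $f_1$.
\item[(ii)] If $\alpha(\mb d)>0$, the solution blows up with profile $f_0$, and
\[
T(\mb d)=T_*(\mb d)-(1+o(1))\,\alpha(\mb d)^{1/\lambda_1}\qquad\mbox{as }\mb d\to\mb d_0.
\]
\item[(iii)] Let $\ell:=|\alpha(\mb d)|^{1/\lambda_1}$. As $\mb d\to\mb d_0$ with $\pm\alpha(\mb d)>0$,
\[
\psi(T_*(\mb d)+\ell t,\ell r)\to\psi^\pm(t,r)
\]
uniformly on compact subsets of $\{t<t_\pm,\ t+r\le0\}$.
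\end{enumerate}
In particular, the hypersurface $\{\alpha=0\}$ is contained in the boundary of $\mc B_0$.
\end{theorem}

\begin{proof}
\emph{Step 1: The hypersurface.}
Take $u_0<T_0$ close to $T_0$. At $(\mb d_0,T_0)$ we have $G_0(p^T)=G_1(p^T)=0$. As $u_0\to T_0$, Lemma \ref{lem:basic} and \eqref{eq:pT} give
\[
(T_0-u_0)\partial_TG_0(p^T)\to\Lambda_0\mb g=1,\qquad(T_0-u_0)\partial_TG_1(p^T)\to\Lambda_1\mb g=0.
\]
The implicit function theorem yields a $C^1$ function $T_*(\mb d)$ with $G_0(p^{T_*})=0$. Set $\beta(\mb d):=G_1(p^{T_*})$. If $\beta(\mb d)=0$, then $p^{T_*}$ lies on the stable manifold of $p_1$. The function $\alpha$ will be a positive multiple of $\beta$, so this proves (i).

We check that $d\beta(\mb d_0)\ne0$. This differential is a functional of the variation $\dot p$ of $p^{T_0}$, and the functional tends to $\Lambda_1$ in $X^*$ as $u_0\to T_0$. There is a smooth $\dot p$ which vanishes near $x=0$ and has $\Lambda_1\dot p\ne0$. Otherwise $\Lambda_1$ would be a multiple of evaluation at $0$. This is incompatible with $\Lambda_1L=\lambda_1\Lambda_1$, since $(Lp)(0)=1$ for $p(x)=x$.

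It remains to realize this $\dot p$ by a variation of $\mb d_0$. By \eqref{eq:recover} it prescribes a smooth $\dot\psi$ on $u=u_0$ which vanishes for $v\le v_1$, for some $v_1>u_0$. Extend $\dot\psi$ slightly beyond $v=T_0$. Solve the linearized equation on a small rectangle in $\{u\le u_0,\ v\ge v_1\}$, with zero data on $v=v_1$, and extend by zero to $v<v_1$. This is a Goursat problem away from the axis. We obtain smooth Cauchy data at $t=u_0$. Cutting them off outside the cone $v\le T_0$ and evolving back to $t=0$ gives the required variation.

\smallskip
\emph{Step 2: Ejection.}
Let $\beta=\beta(\mb d)\ne0$, use the tip $T_*$, and let $\theta:=\tau+\log(T_*-u_0)\ge0$. Write the solution as $p_1+w+\delta$, where $p_1+w$ is the solution with initial value $p^{T_*}-\beta\mb e$. This initial value lies on the stable manifold. So $\|w(\theta)\|\le\varepsilon e^{-\omega\theta}$, where $\varepsilon$ is as small as we wish if $u_0$ is close to $T_0$ and $\mc U$ is small. The difference satisfies
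\[
\delta(\theta)=\beta e^{\lambda_1\theta}\mb e+\int_0^\theta S(\theta-\theta')\big[\mc N(w+\delta)-\mc N(w)\big]\,d\theta'.
\]
The bracket is $O((\|w\|+\|\delta\|)\|\delta\|)$. A continuity argument gives $\|\delta(\theta)\|\le2\|\mb e\||\beta|e^{\lambda_1\theta}$ for $\theta\le\theta_\beta$, where $|\beta|e^{\lambda_1\theta_\beta}=\varepsilon$.

Now fix $u_0$ and $\varepsilon$ and let $\mb d\to\mb d_0$. Then $w$ converges to the function $w_0$ belonging to $\mb d_0$, and $\delta/\beta$ converges, locally uniformly in $\theta$, to the solution of
\[
\delta_0(\theta)=e^{\lambda_1\theta}\mb e+\int_0^\theta S(\theta-\theta')\mc N'(w_0)\delta_0\,d\theta'.
\]
By \eqref{eq:semigroup} and dominated convergence, $e^{-\lambda_1\theta}\delta_0(\theta)\to K\mb e$ with $K=1+O(\varepsilon)>0$. We define
\[
\alpha:=K(T_*-u_0)^{\lambda_1}\beta,\qquad\mbox{so that}\qquad K\beta e^{\lambda_1\theta}=\alpha e^{\lambda_1\tau}.
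\]

Let $\pm$ be the sign of $\alpha$ and put $\delta^\pm(\theta):=w^\pm(\tau+\log\ell)$. By \eqref{eq:past}, $\delta^\pm(\theta)=K\beta e^{\lambda_1\theta}\mb e+O(\beta^2e^{2\lambda_1\theta})$ for $\theta\le\theta_\beta$. The difference $\Delta:=\delta-\delta^\pm$ solves the linearized equation at $p_1$ with a source of size
\[
\|\mc N(w+\delta)-\mc N(w)-\mc N(\delta^\pm)\|\lesssim|\beta|e^{\lambda_1\theta}\big(e^{-\omega\theta}+\|\Delta\|\big).
\]
Gronwall's inequality, started at any fixed $\theta_1$, gives
\[
\sup_{\theta_1\le\theta\le\theta_\beta}\frac{\|\Delta(\theta)\|}{|\beta|e^{\lambda_1\theta}}\lesssim\frac{\|\Delta(\theta_1)\|}{|\beta|e^{\lambda_1\theta_1}}+e^{-\omega\theta_1},
\]
with a constant independent of $\theta_1$ and $\mb d$. The right--hand side tends to zero if first $\mb d\to\mb d_0$ and then $\theta_1\to\infty$. Hence $\Delta(\theta_\beta)\to0$. At $\theta=\theta_\beta$ the argument of $w^\pm$ is the fixed number $\lambda_1^{-1}\log(K\varepsilon)$. By continuous dependence,
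\begin{equation}\label{eq:limit}
p(\tau-\log\ell)\to p^\pm(\tau)\quad\mbox{in }X,\mbox{ locally uniformly for }\tau<\tau_\pm.
\end{equation}
The shift by $-\log\ell$ is the rescaling by $\ell$ about $(T_*,0)$. This proves (iii).

\smallskip
\emph{Step 3: Collapse.}
Let $\alpha>0$. By Theorem \ref{thm:orbit}, Lemma \ref{lem:open} applies to $\psi^+$ with $T=-1$. By \eqref{eq:limit}, the rescaled solutions satisfy its hypothesis once $\mb d$ is close to $\mb d_0$. They therefore blow up with profile $f_0$ at times tending to $-1$. Undoing the rescaling and shrinking $\mc U$ gives (ii).
\end{proof}

\begin{remark}
Admissible data $\mb d_0$ are obtained by extending the data of $f_1(\frac r{T_0-t})$ smoothly, and otherwise arbitrarily, to $r>T_0$. They exist with finite energy and any degree. If $\mb d_\mu$ is a $C^1$ family through $\mb d_0$ with $\alpha':=\frac d{d\mu}\alpha(\mb d_\mu)|_{\mu=0}>0$, then (ii) and $\lambda_1>1$ give
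\[
T_0-T(\mb d_\mu)\sim(\alpha'\mu)^{1/\lambda_1}\qquad(\mu\to0+).
\]
The exponent and the limit $\psi^+$ do not depend on $\mb d_0$ or on the family. Numerically, $\lambda_1\approx6.3336$ \cite{BCT}.
\end{remark}

\begin{remark}
The theorem does not decide the fate of data with $\alpha<0$. The proof of Proposition \ref{prop:mono} uses $a\ge0$ in the northern hemisphere. For $\psi^+$ this follows from monotonicity, and we have no substitute for it in the case of $\psi^-$.
\end{remark}

\end{document}
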